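# Curvature-free improvements of the Choi–Wang eigenvalue bound

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every closed embedded minimal surface in $S^3$ satisfies $\lambda_1\ge 1+c_0$, where $c_0>0$ is an absolute constant. In every dimension $n$, we improve the bound $\lambda_1\ge n/2$ by an explicit amount depending only on $n$ and the volume.

## 1. Introduction

Let $\Sigma^n\subset S^{n+1}$, $n\ge2$, be a smooth closed connected embedded minimal hypersurface. Let $A$ be its second fundamental form and $\lambda_1$ its first positive Laplace eigenvalue. Yau conjectured that $\lambda_1=n$.

**Known results.** Choi and Wang [CW] proved $\lambda_1\ge n/2$. For $n=2$, the compactness theorem of [CS] gives a gap depending on the genus. Gaps depending on $|A|_{\max}$ were obtained in [Z1, DSS, JTZ]; see also [Yu]. The best general bound I know is the main theorem of Zhao [Z2]: if $\Sigma$ is not totally geodesic, then
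$$\lambda_1>\frac n2+\frac{\sqrt{n^2-1}}{48|A|_{\max}}\left[\Big(\tfrac{10}{\sqrt{11}}-\sqrt{\tfrac{n+1}n}\Big)|A|_{\min}+\tfrac{13\sqrt n}{2\sqrt{11}}-\tfrac{n+2}{\sqrt{n+1}}\right].\tag{1.1}$$
Chen [Ch] has since proved the conjecture when $|A|$ is constant, extending the isoparametric case [TY]. The papers [GY, Z3] reduce the general conjecture to an open conjecture on the Dirac operator.

As Zhao points out, the general gaps degenerate when the curvature blows up. In $S^3$, the gap in (1.1) tends to zero along every sequence of surfaces whose genus tends to infinity. To my knowledge, the uniform constant $n/2$ has not been improved in any dimension $n\ge2$.

**New results.**

**Theorem A.** *There is an absolute constant $c_0>0$ such that every closed embedded minimal surface in $S^3$ satisfies*
$$\lambda_1\ge 1+c_0 .$$

**Theorem B.** *Let $n\ge 2$ and $\Theta=\operatorname{Vol}(\Sigma)/\operatorname{Vol}(S^n)$. Then*
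$$\lambda_1>\Big(\frac12+\frac{10^{-18}}{\Theta^2}\Big)n .$$

Theorem A removes all dependence on curvature, genus and area. Theorem B gives a gap linear in $n$ that is uniform on families of bounded $\Theta$, however large their curvature.

The constant $c_0$ comes from a compactness argument and is not computed. For $n\ge3$ I do not obtain a gap depending only on $n$. The bound (1.1) can be better than Theorem B when the volume is large or the curvature is pinched.

**Methods.** Theorem A rests on a uniform Hölder estimate with exponent strictly above $1/2$. It starts from the two-point method of Ishii and Lions [IL] and from couplings of Brownian motions on minimal surfaces, as studied by Neel [N]. The passage to the spectrum uses a splitting in the style of Keller and Liverani [KL].

Theorem B is proved by averaging $\Sigma$ over random rotations. It uses the two-sided Dirichlet-to-Neumann operator, as in [Z2], and a square function estimate of McIntosh's type [M]. Related uses of the spherical heat kernel appear in [CLY, Ch].

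## 2. Preliminaries

Write $\Delta$ and $D^2$ for the Laplacian and Hessian of the sphere, and $L=-\Delta_\Sigma$. Integrals without a domain are over $S^{n+1}\setminus\Sigma$.

Let $d$ be the spherical distance and $d_\Sigma$ the distance to $\Sigma$. By minimality, the Jacobian of the normal exponential map is nonincreasing up to the cut locus. Hence, as distributions,
$$\Delta d_\Sigma\le0\ \text{ off }\Sigma,\qquad \Delta d_\Sigma^2\le2\ \text{ on }S^{n+1}.\tag{2.1}$$

Let $w$ be continuous on the sphere and smooth up to $\Sigma$ from each side. Let $g_w$ be the sum of its two outward normal derivatives. When Reilly's formulas [R] for the two sides are added, the terms containing $A$ cancel:
$$\int |D^2w|^2-(\Delta w)^2+n|\nabla w|^2=2\int_\Sigma g_w\,Lw .\tag{2.2}$$

For $u\in C^\infty(\Sigma)$, let $\hat u$ be its harmonic extension to both sides, and put $\Lambda u=g_{\hat u}$. The operator $\Lambda$ is elliptic, self-adjoint and nonnegative, and its kernel consists of the constants. Put
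$$\|u\|_\Lambda^2=\int_\Sigma u\Lambda u=\int|\nabla\hat u|^2 .$$
Then (2.2) gives
$$2\int_\Sigma \Lambda u\,\big(L-\tfrac n2\big)u=\int|D^2\hat u|^2 .\tag{2.3}$$

## 3. Theorem A from a Hölder estimate

In Sections 3 and 4, $n=2$, and $c,C$ denote positive absolute constants. Put
$$\mathcal R=(1+L)^{-1},\qquad \alpha=\tfrac12+\varepsilon,\qquad [u]=\sup_{x\ne y\in\Sigma}\frac{|u(x)-u(y)|}{d(x,y)^\alpha}.$$

**Proposition 3.1.** *There is an absolute $\varepsilon\in(0,\frac14)$ such that, for every $\Sigma$ and every $\phi\in C^\infty(\Sigma)$,*
$$[\mathcal R\phi]\le\max\Big\{\frac{[\phi]}{2+\varepsilon},\ \varepsilon^{-2}\operatorname{osc}\phi\Big\}.$$

We prove this in Section 4. Define $|u|_*=\min_{a\in\mathbb R}\|\hat u-a\|_{L^2(S^3)}$.

**Lemma 3.2.** *For $h\in C^\infty(\Sigma)$, we have $\sum_{i\ge1}|(2\mathcal R)^ih|_*^2\le4\|h\|_\Lambda^2$.*

*Proof.* Given $u$, solve $\Delta\psi=\widehat{Lu}$ on both sides with $\psi|_\Sigma=0$. By (2.2), $\|D^2\psi\|_2\le\|\widehat{Lu}\|_2$. Since $\int\nabla\hat u\cdot\nabla\psi=0$, polarizing (2.2) and using Green's formula gives
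$$\int \langle D^2\hat u,D^2\psi\rangle=\int_\Sigma g_\psi Lu=\|\widehat{Lu}\|_2^2 .$$
Hence $|Lu|_*\le\|D^2\hat u\|_2$. By (2.3) and the Poincaré inequality on $S^3$,
$$\begin{aligned}\|(1+L)u\|_\Lambda^2-4\|u\|_\Lambda^2&=2\|D^2\hat u\|_2^2+\|(L-1)u\|_\Lambda^2\\&\ge2|Lu|_*^2+3|(L-1)u|_*^2\ \ge\ |u|_*^2 .\end{aligned}$$
Apply this to $u=(2\mathcal R)^ih$ and sum over $i$. ∎

*Proof of Theorem A.* We may assume $\lambda_1\le1+\varepsilon/2$. Let $f$ be a first eigenfunction with $\operatorname{osc}f=1$. Proposition 3.1, applied to $\phi=(1+\lambda_1)f$, gives $[f]\le3\varepsilon^{-2}$.

We first show that $|f|_*\ge c$. For $p\in\Sigma$ we have $|f(x)-f(p)|\le\frac18+C|x-p|^2$ on $\Sigma$. By (2.1), $\Delta\sqrt{d_\Sigma}\le-c$ off $\Sigma$. The maximum principle therefore gives
$$|\hat f(x)-f(p)|\le\tfrac18+C|x-p|^2+C'\sqrt{d_\Sigma(x)}\quad\text{on }S^3.$$
So $\hat f$ is within $1/4$ of $\max f$ on one ball of fixed radius, and within $1/4$ of $\min f$ on another. This gives $|f|_*\ge c$.

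Next, fix $\varrho>0$. Given $\phi$, extend it to $S^3$ with the same Hölder seminorm. Average the extension against a fixed smooth probability density on the rotations that move points by at most $\varrho$. The resulting smooth function $\phi^\varrho$ satisfies
$$[\phi-\phi^\varrho]\le2[\phi],\qquad\operatorname{osc}(\phi-\phi^\varrho)\le2\varrho^\alpha[\phi],\qquad\|\phi^\varrho\|_\Lambda\le C_\varrho[\phi].$$
Since $\mathcal R$ does not increase oscillation, Proposition 3.1 iterates to
$$[\mathcal R^k\psi]\le(2+\varepsilon)^{-k}[\psi]+\varepsilon^{-2}\operatorname{osc}\psi .$$
We can thus fix first $k$ and then $\varrho$, both absolute, so that $\mathcal Q=(2\mathcal R)^k$ satisfies $[\mathcal Q(\phi-\phi^\varrho)]\le\frac12[\phi]$.

Put $f_0=f$ and $f_{j+1}=\mathcal Q(f_j-f_j^\varrho)$. Then $[f_j]\le C2^{-j}$ and
$$\mathcal Q^Jf=f_J+\sum_{j<J}\mathcal Q^{J-j}f_j^\varrho .$$
Lemma 3.2 and Minkowski's inequality give $\sum_{J\ge1}|\mathcal Q^Jf|_*^2\le C$. Since $|f|_*\ge c$,
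$$\sum_{J\ge1}\Big(\frac2{1+\lambda_1}\Big)^{2kJ}\le C .$$
Hence $\lambda_1\ge1+c_0$. ∎

## 4. Proof of Proposition 3.1

We construct a coupling that is just sufficient for the exponent $1/2$. Failure at a slightly larger exponent forces the coupled process to spend a definite time in degenerate configurations (Steps 1–4). We then show that it cannot do so (Steps 5–6).

Suppose the proposition is false. Along a sequence $\varepsilon\to0$, there are then surfaces $\Sigma$ and functions $u=\mathcal R\phi$ with
$$0\le\phi\le1,\qquad[u]>\varepsilon^{-2},\qquad[\phi]<(2+\varepsilon)[u].$$
The maximum principle gives $0\le u\le1$ and $|Lu|\le1$.

Because $\Sigma$ is embedded, $u$ is Lipschitz for $d$. So $[u]$ is attained at a pair $x_0\ne y_0$. Put $r=d(x_0,y_0)$ and $\omega=u(x_0)-u(y_0)=[u]r^\alpha\le1$. Then
$$r\le r/\omega\le\varepsilon^2.\tag{4.1}$$
On $\Sigma\times\Sigma$ define
$$\varrho=\frac{d(x,y)}r,\qquad W=\frac{u(x)-u(y)}\omega-\varrho^\alpha+\varepsilon^2u(x)^2 .$$
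Then $W\le\varepsilon^2$ and $W(x_0,y_0)\ge0$. We work near the set $\frac12\le\varrho\le2$.

### Step 1. Two planes

Identify $T_xS^3$ with $T_yS^3$ by parallel transport, and let $e$ be the unit direction from $y$ to $x$. Let $P,P'$ denote the tangent planes of $\Sigma$ at $x,y$, and also the projections onto them. Let $\nu,\nu'$ be their unit normals. Put
$$a=\langle\nu,e\rangle,\quad a'=\langle\nu',e\rangle,\quad\gamma=\langle\nu,\nu'\rangle,\quad h=\gamma-3aa',\quad g_0=|h|+\gamma h\ge0 .$$

Let $H=I-\frac32e\otimes e$. Its traces on $P$ and $P'$ are $m=\frac12+\frac32a^2$ and $m'=\frac12+\frac32a'^2$. Put $s=\sqrt{m'/m}\in[\frac12,2]$.

Let $\sigma_1\ge\sigma_2$ be the singular values of $J=PH|_{P'}$. From $H^2=I-\frac34e\otimes e$ and $\operatorname{cof}H=-\frac12I+\frac32e\otimes e$ we get
$$|J|^2=\tfrac14+\tfrac34(a^2+a'^2)+(\gamma-\tfrac32aa')^2=mm'+\gamma h,\qquad\det J=-h/2 .$$
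Therefore
$$(\sigma_1+\sigma_2)^2=mm'+g_0,\qquad\sigma_1\ge\tfrac14,\qquad\sigma_2\le2|h|.\tag{4.2}$$

For $h\neq0$, let $O:P'\to P$ be the isometric factor in the polar decomposition of $J$. Then
$$|sO-I|^2\le Cg_0/|h|.\tag{4.3}$$
To see this, choose the sign of $\nu'$ so that $h<0$. Then $g_0/|h|=1-\gamma$, so we may assume that the angle $\vartheta$ between the normals is small. After rotating $P$ onto $P'$, the matrix $J$ has positive determinant and is within $C\vartheta$ of a symmetric matrix of trace $m'\ge\frac12$. Its polar factor is a positive multiple of $J+\operatorname{cof}J$, so it is within $C\vartheta$ of $I$. Also $|s-1|\le C\vartheta$. This proves (4.3).

### Step 2. The coupling

Let $R\ge1$ be a large absolute constant, to be fixed in Step 3, and put $M=R^2/\varepsilon$. Choose smooth functions $\chi,\mu$ of $(x,y)$ with values in $[0,1]$ such that:

- $\chi=0$ if $|h|\le R\varepsilon$, and $\chi=1$ if $|h|\ge2R\varepsilon$;
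- $\mu=0$ if $|r\nabla_xW|^2\le\varepsilon/R$, and $\mu=1$ if $|r\nabla_xW|^2\ge2\varepsilon/R$.

Put $b=1-\chi^2$. We can arrange that $\sqrt b$ and $\sqrt\mu$ are smooth.

Where $|h|<3R\varepsilon$, we have $\sigma_1>\sigma_2$. There, write $O=O_1+O_2$ according to the two singular directions, and let $\Pi$ be the projection onto the second singular direction in $P$. Both $O_1$ and $\Pi$ are smooth across $h=0$. Put $K=s(O_1+\chi O_2)$ there, and $K=sO$ elsewhere.

For independent standard Gaussian vectors $\eta\in P'$ and $\eta_1,\eta_2\in P$, set
$$\xi=K\eta+s\sqrt b\,\Pi\eta_1+\sqrt\mu\,\eta_2,\qquad\zeta=\xi-\eta,\qquad q=\mathbb E|\zeta|^2 .$$
The covariance of $\xi$ is $(s^2+\mu)P$. Hence $|s^2+\mu-1|\le C\sqrt q$. By (4.3),
$$b/4\le q\le C\Big(\frac{g_0}{R\varepsilon}+b+\mu\Big).\tag{4.4}$$
By (4.2),
$$-\mathbb E\,H(\zeta,\zeta)=2s\big(\sigma_1+\chi\sigma_2-\sqrt{mm'}\big)-\mu m\ \ge\ cg_0-CR\varepsilon b-2\mu.\tag{4.5}$$

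For functions $F$ on $\Sigma\times\Sigma$, define
$$\mathcal GF=\mathbb E\operatorname{Hess}F\big((\xi,\eta),(\xi,\eta)\big),\qquad\Gamma(F)=\mathbb E\big(dF(\xi,\eta)\big)^2 .$$
Both $\xi$ and $\eta$ are isotropic in their planes, and $\Sigma$ is minimal. So $\mathcal G$ may also be computed with the Hessian of $S^3\times S^3$.

### Step 3. A differential inequality

Put $g=g_0+\mu+r^2\Gamma(W)$. We claim that, for $R$ large and then $\varepsilon$ small, on the set
$$\mathcal O=\{\tfrac12<\varrho<2,\ W>-1/M\}$$
we have
$$\mathcal GW+M\Gamma(W)\ge\frac\varepsilon4\Big(1+\frac q{r^2}\Big)+\frac{cg-CR\varepsilon b}{r^2}.\tag{4.6}$$

We estimate the three terms of $W$. Since $\Delta_\Sigma u=u-\phi$,
$$\mathcal G\,\frac{u(x)-u(y)}\omega\ge-(1+\varepsilon)\varrho^\alpha-\frac1M-\varepsilon^2-\frac{C\sqrt q}\omega .$$
Also,
$$\mathcal G\big(\varepsilon^2u(x)^2\big)\ge\tfrac12\varepsilon^2|\nabla u(x)|^2-C\varepsilon^2 .$$

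Let $\perp$ denote the component orthogonal to $e$. The first variation of $d$ is $\langle\zeta,e\rangle$, and its second variation is
$$\cot d\,|\zeta^\perp|^2-2\tan(d/2)\langle\xi^\perp,\eta^\perp\rangle .$$
We have $d\cot d\le1$, and $\mathbb E\langle\xi^\perp,\eta^\perp\rangle$ is within $C\sqrt q$ of $2-|Pe|^2$. Thus
$$-\mathcal G\varrho^\alpha\ge\frac{\alpha\varrho^{\alpha-2}}{r^2}\big(-\mathbb EH(\zeta,\zeta)-\varepsilon q\big)+(1+2\varepsilon)\varrho^\alpha-C\big(|Pe|^2+\sqrt q+r^2\big).$$

By (4.1), $C\sqrt q/\omega\le\varepsilon q/r^2+C\varepsilon^3$. To bound $|Pe|$, note that
$$r\nabla_xW=r(\omega^{-1}+2\varepsilon^2u)\nabla u(x)-\alpha\varrho^{\alpha-1}Pe .$$
Considering separately the cases $\mu=1$ and $\mu<1$ gives
$$|Pe|^2\le\mu+C\varepsilon/R+C\varepsilon^4|\nabla u(x)|^2 .$$

Adding these estimates and using (4.5), we obtain, with constants independent of $R$,
$$\mathcal GW\ge\frac\varepsilon2-\frac{C\varepsilon}R-C\varepsilon^2+\frac{cg_0-CR\varepsilon b-C\varepsilon q-C\mu}{r^2}.$$
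Finally, $Mr^2\Gamma(W)\ge M\mu|r\nabla_xW|^2\ge R\mu$. Together with (4.4), this proves (4.6) for large $R$. We now fix $R$.

We record one consequence of the definitions. If $g<1$, then $\mu<1$, so $|r\nabla_xW|\le C\sqrt\varepsilon$. Since $\Gamma(W)\ge|\nabla_yW+K^T\nabla_xW|^2$, it follows that
$$\Big|\alpha\varrho^{\alpha-1}P'e-\frac r\omega\nabla u(y)\Big|=|r\nabla_yW|\le\sqrt g+C\sqrt\varepsilon\qquad\text{if }g<1.\tag{4.7}$$

### Step 4. The time spent near $h=0$ is bounded below

Let $(X,Y)$ be the diffusion with generator $\mathcal G$ started at $(x_0,y_0)$. Realize it by a stochastic differential equation with smooth coefficients, driven by three independent Brownian motions corresponding to $\eta,\eta_1,\eta_2$.

We call the first the *common noise*. It alone drives $Y$, which is Brownian motion on $\Sigma$. The other two form the *private noise* of $X$.

Define the *clock*
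$$\ell_t=\int_0^t(1+q/r^2)\,dt' .$$
Stop at the first time $T$ at which $(X,Y)$ leaves $\mathcal O$ or $\ell_t=1$. We say that $X$ is *alive* before $T$.

Put $Z=(X-Y)/r\in\mathbb R^4$. Parallel transport differs from the identity by at most $Cr$, and $\Delta_\Sigma x=-2x$. Therefore
$$\text{the drift and quadratic variation of $Z$ are bounded by }C\,d\ell.\tag{4.8}$$

Set
$$\mathsf B=\mathbb E\int_0^T\frac b{r^2}\,dt,\qquad\mathsf G=\mathbb E\int_0^T\frac g{r^2}\,dt,\qquad\pi_0=\mathbb P(W_T=-1/M).$$
By (4.4), $\mathsf B\le4$. On $\mathcal O$ we have $e^{-1}\le e^{MW}\le1+C\varepsilon$, and $e^{MW}\ge1$ initially. So Dynkin's formula for $e^{MW}$ and (4.6) give
$$\pi_0+\mathbb E\ell_T+\mathsf G/\varepsilon\le C(\mathsf B+\varepsilon).$$
If $W_T>-1/M$, then either $\ell_T=1$ or $|Z_T-Z_0|\ge\frac13$. Hence (4.8) gives $1-\pi_0\le C\,\mathbb E\ell_T$. We conclude that, for small $\varepsilon$,
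$$\mathsf B\ge c,\qquad\mathsf G\le C\varepsilon.\tag{4.9}$$

Call the measure $b(X,Y)r^{-2}\,dt$ on $[0,T)$ the *bad time*. We will contradict (4.9) by showing that its expected total mass $\mathsf B$ tends to zero.

### Step 5. Separated copies

A *copy of $X$ born at clock value $l$* solves the same equation, with the same initial point and the same common noise. Its private noise equals that of $X$ until $\ell=l$, and is independent afterwards.

Each copy $X^i$ has its own clock, stopping time and process $Z^i$. The pair $(X^i,Y)$ has the same law as $(X,Y)$. In particular, (4.8) and the bound on $\mathsf G$ hold for every copy.

Let $F$ be a smooth real function of finitely many of the stopped processes $Z^i$. Then
$$\mathbb E\int\mathbf 1_{\{|F|<\kappa\}}\,d\langle F\rangle\le C_F\,\kappa\qquad(\kappa>0).\tag{4.10}$$
Indeed, apply Itô's formula to $\psi(F)$, where $\psi$ is convex, $\psi''=1$ on $[-\kappa,\kappa]$ and $|\psi'|\le2\kappa$. Then use (4.8) and the fact that all clocks are at most $1$.

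**Lemma 4.1.** *Fix $\delta>0$. Let $X^0=X$, and let $X^1,\dots,X^{13}$ be copies. Consider the times at which all fourteen are alive and $|Z^i-Z^j|\ge\delta$ for all $i\ne j$. The expected bad time of this set tends to $0$ as $\varepsilon\to0$.*

*Proof.* Push the expected bad time of this set forward by the bounded variables
$$y,\quad P',\quad\Pi_0,\quad\big(z_i,P_i,K_i,\min\{g(X^i,Y),1\}\big)_{i=0}^{13},$$
where $z_i$ is the value of $Z^i$. Let $\mathfrak m$ be a subsequential weak limit of these measures. We show that $\mathfrak m=0$.

Define $p(z)=z/|z|^{3/2}$ and $p_i=p(z_i)$. Then
$$Dp=|p|^3I-\tfrac32|p|\,p\otimes p,$$
which equals $|p|^3H$ for $e=z/|z|$.

Since $\mathsf G\to0$, all the variables $g$ vanish on $\operatorname{supp}\mathfrak m$. Three facts follow on this support:

1. $h_0=0$, by the definition of $b$.
2. If $h_i\ne0$, then $K_i=I$ on $P'$, by (4.3).
3. $p_i=\bar p+t_i\nu'$ with $\bar p\in P'$ independent of $i$, by (4.7). The numbers $t_i$ are distinct.

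By fact 3, the functions $F_i=(p_i-p_0)\wedge(p_1-p_0)$ vanish on the support. Apply (4.10) to their components, keeping only the quadratic variation due to the common noise. Let $\varepsilon\to0$ and then $\kappa\to0$.

We find that, $\mathfrak m$-almost everywhere, the derivative of every $F_i$ vanishes under the variations
$$\dot p_j=Dp(z_j)(K_j-I)\eta,\qquad\eta\in P' .$$
This says that $P'\dot p_i$ is an affine function of $t_i$. So there are endomorphisms $U,V$ of $P'$ such that
$$P'Dp(z_i)(K_i-I)=U+t_iV\qquad(0\le i\le13).\tag{4.11}$$

With $|p|^2=|\bar p|^2+t^2$, put $Q(t)=|p|^3I-\frac32|p|\,\bar p\otimes\bar p$ on $P'$. By (4.11),
$$Q(t_i)+U+t_iV=|p_i|^3J_i^TK_i,$$
and this matrix is singular whenever $h_i=0$. On the other hand,
$$\det\big(Q(t)+U+tV\big)=R_1(t)+|p|R_2(t),$$
where $R_1$ is a monic polynomial of degree $6$ and $R_2$ is a polynomial of degree at most $3$. Every zero is a root of $R_1^2-|p|^2R_2^2$, which has degree $12$.

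Thus at least two of the fourteen indices have $h_i\ne0$. By fact 2 and (4.11), $U=V=0$. Fact 1 now gives $\det Q(t_0)=0$, that is, $t_0^2/|p_0|^2=\frac13$. Consequently,
$$F=\frac{\langle p_0,p_0-p_1\rangle^2}{|p_0|^2|p_0-p_1|^2}-\frac13$$
vanishes $\mathfrak m$-almost everywhere.

This function is smooth near the $\delta$-separated configurations. Apply (4.10) to a smooth extension of it, now keeping only the quadratic variation due to the private noise $s\sqrt b\,\Pi\eta_1$ of $X$. We obtain $(D_{z_0}F)\Pi_0=0$ $\mathfrak m$-almost everywhere.

But when $h_0=0$, the range of $\Pi_0$ is the kernel of $J_0^T=P'H|_{P_0}$. Moving $z_0$ in this direction moves $p_0$ along $\nu'$ with nonzero speed. Along that line,
$$F=\frac{t^2}{t^2+|\bar p|^2}-\frac13,$$
which has nonzero derivative at its zeros. Hence $\mathfrak m=0$. ∎

### Step 6. Separated copies are usually present

Fix $\beta>0$. All choices in this step are independent of $\varepsilon$.

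**Claim.** *For each $\delta>0$ there is a finite family of copies with the following property. Outside a set of expected bad time at most $\beta$, some member is already born, is alive, and satisfies $|Z^i-Z|\le\delta$.*

Let $k$ copies be born at each clock value $j\sigma<1$, $j=0,1,\dots$. Fix $l\in(j\sigma,(j+1)\sigma)$. Consider $X$ together with the $k$ copies born at $j\sigma$. These $k+1$ processes are exchangeable.

Assign to each the time at which its clock reaches $l$ while it is alive, or $-1$ if this never happens. The probability that $X$ has strictly the largest value is at most $1/(k+1)$. Outside this event, if $X$ is alive at clock value $l$, then at that moment one of these copies is alive with clock in $[j\sigma,l]$.

By (4.8) and Doob's inequality, outside an event of probability $C(k+1)\sigma/\delta^2$, each of the $k+1$ processes $Z^i$ stays within $\delta/2$ of the common birth position while its own clock is in $[j\sigma,(j+1)\sigma]$.

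Bad time is at most $4\,d\ell$. Integrate over $l$, and choose $k$ large and then $\sigma$ small. This proves the claim.

Next, while a copy is born and alive, the private noise of $X$ contributes at least $c\,b\,r^{-2}dt$ to the quadratic variation of $Z^i-Z$. Apply (4.10) to the coordinates of $Z^i-Z$. The expected bad time during which this copy is born, alive and within distance $\kappa$ of $Z$ is then at most $C\kappa$.

Start with $\delta_1=1$. Given $\delta_j$, take a family $\mathcal F_j$ from the claim. Then choose $\delta_{j+1}<\delta_j/2$ so small that, outside expected bad time $\beta$, no born and living member of $\mathcal F_j$ is within $2\delta_{j+1}$ of $Z$. Do this for $j=1,\dots,13$.

Outside expected bad time $26\beta$, there are then living copies $X^j\in\mathcal F_j$ with
$$2\delta_{j+1}<|Z^j-Z|\le\delta_j\qquad(1\le j\le13).$$
Together with $X$, they are $\delta_{14}$-separated. The number of possible tuples is independent of $\varepsilon$, so Lemma 4.1 gives $\limsup\mathsf B\le26\beta$.

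Since $\beta$ is arbitrary, this contradicts (4.9). Proposition 3.1 and Theorem A follow. ∎

## 5. Proof of Theorem B

Put $N=n+1$ and $P_t=e^{t\Delta}$. Recall that $\Theta\ge1$. In this section,
$$\varepsilon=3\cdot10^{-18}\,n/\Theta^2 .$$
We suppose that $\lambda_1-n/2\le\varepsilon/3$ and derive a contradiction.

### Step 1. Averaging over rotations

Let $Z$ range over the Killing fields $x_i\partial_j-x_j\partial_i$, $i<j$, so that $\sum Z^2=\Delta$. Average the measures $d\mathrm{vol}_\Sigma$ and $\nu\otimes\nu\,d\mathrm{vol}_\Sigma$ against the corresponding heat kernel of $SO(n+2)$ at time $t>0$.

The averages have smooth densities $\rho=\rho_t>0$ and $\rho B$, where $B\ge0$, $\operatorname{tr}B=1$ and $\partial_t\rho=\Delta\rho$. Every rotated copy of $\Sigma$ is minimal, so $T=\rho(I-B)$ is divergence-free.

**Lemma 5.1.** *For $t>0$ and smooth $\varphi$:*

*(a) $1-|B|^2\ge2nt$ if $4Nt\le1$.*

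*(b) $\rho_t\le\Theta/(2\sqrt t)$ if $nt\le1$.*

*(c) $\int\rho_t\varphi^2\le\Theta\big(s^{-1/2}\|\varphi\|_2^2+2s^{1/2}\|\nabla\varphi\|_2^2\big)$ if $0<s\le1/n$.*

*Proof.* (a) At a given point, choose the orthonormal basis of Killing fields to consist of transvections and of rotations fixing the point. On symmetric 2-tensors, the transvections contribute the rough Laplacian to $\sum\mathcal L_Z^2$. The rotations contribute $-2N$ times the trace-free part.

The rough heat flow preserves nonnegative tensors. So $B=I/N+e^{-2Nt}(B'-I/N)$ with $B'\ge0$ and $\operatorname{tr}B'=1$. Hence
$$1-|B|^2\ge\tfrac nN(1-e^{-4Nt})\ge2nt .$$

(b) Write the heat kernel of $S^N$ as $F(v)$, where $v=\langle x,y\rangle$. Then $F''\ge0$, because by the Gegenbauer expansion $F''$ is a positive multiple of the heat kernel of $S^{N+4}$.

Let $\bar F$ be the mean of $F$ over an equator through $x$. Solve the zonal Poisson equation on $S^n$,
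$$(1-v^2)\psi''-nv\psi'=\bar F-F .$$
Differentiating twice gives
$$(1-v^2)\psi''''-(n+4)v\psi'''-(2n+2)\psi''=-F'' ,$$
so $\psi''\ge0$ by the maximum principle. Thus $\Delta_\Sigma\psi(v)\le\bar F-F$. Integrating over $\Sigma$ gives $\rho_t(x)\le\Theta\int_{S^n}F$.

The last integral is the heat kernel at $(0,0)$ of $\partial_\theta^2-n\tan\theta\,\partial_\theta$. Conjugation by $\cos^{n/2}\theta$ turns this operator into $\partial_\theta^2+\frac n2-\frac{n(n-2)}4\tan^2\theta$. By the Feynman–Kac formula, the kernel is at most $e^{nt/2}/\sqrt{4\pi t}\le1/(2\sqrt t)$.

(c) First, $\int\rho_t(P_s\varphi)^2\le\|\rho_s\|_\infty\|\varphi\|_2^2$. Next, the inequality $(1-e^{-s\lambda})^2/\lambda\le\int_0^se^{-r\lambda}dr$ and Schur's test give, for any $h$,
$$\begin{aligned}\Big(\int\rho_th\,(1-P_s)\varphi\Big)^2&\le\|\nabla\varphi\|_2^2\int_0^s\langle P_r(\rho_th),\rho_th\rangle\,dr\\&\le\|\nabla\varphi\|_2^2\int_0^s\|\rho_r\|_\infty dr\int\rho_th^2 .\end{aligned}$$
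Write $\varphi=P_s\varphi+(1-P_s)\varphi$ and use (b). ∎

Define the form
$$\mathcal D_t(w,\varphi)=\int T(\nabla w,\nabla\varphi)-\frac n2\int\rho w\varphi,\qquad\mathcal D_t(w)=\mathcal D_t(w,w).$$
Bochner's formula and $\operatorname{div}T=0$ give
$$2\mathcal D_t(w,-\Delta w/\rho)=\mathsf R(w):=\int|D^2w|^2-2\Delta w\,\langle B,D^2w\rangle+(\Delta w)^2 .$$
Since $|D^2w-(\Delta w)B|^2\ge0$ and $\operatorname{tr}\big(B(D^2w-\Delta w\,I)^2\big)\ge0$, we have
$$\mathsf R(w)\ge\int(1-|B|^2)(\Delta w)^2,\qquad\mathsf R(w)\ge\int\operatorname{tr}\big((I-B)(D^2w)^2\big).\tag{5.1}$$

### Step 2. Choosing a frequency

Let $\mathcal D_0$ be the form of $L-n/2$ on $\Sigma$. It is nonnegative on functions of mean zero by [CW]. Let $f$ be a first eigenfunction of unit $L^2$ norm, and put
$$v_s=(1+s\Lambda)^{-2}f,\qquad w_s=s\Lambda v_s .$$
By (2.3),
$$s\frac d{ds}\mathcal D_0\big((1+s\Lambda)^{-1}f\big)=-2\mathcal D_0(w_s,v_s+w_s)\le-2\mathcal D_0(w_s).$$
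Hence $\int_0^\infty\mathcal D_0(w_s)\frac{ds}s\le\varepsilon/6$. The spectral theorem gives
$$\int_0^\infty\|w_s\|^2\frac{ds}s=\frac16,\qquad\int_0^\infty\big\langle(s\Lambda+(s\Lambda)^{-1})w_s,w_s\big\rangle\frac{ds}s=\frac23 .$$
So for some $s$, which we write as $1/\tau$,
$$\mathcal D_0(w_s)+\varepsilon\big\langle(\Lambda/\tau+\tau\Lambda^{-1})w_s,w_s\big\rangle\le5\varepsilon\|w_s\|^2.\tag{5.2}$$

For a function $w$ on the sphere with $\int\rho w=0$, let $v$ solve $-\Delta v=\rho w$ with $\int\rho v=0$. Put $E=\|\nabla w\|_2^2$ and $F=\|\nabla v\|_2^2$. Define
$$\Phi(t)=\min\Big\{\mathcal D_t(w)+\varepsilon\big(E/\tau+\tau F\big):\ \int\rho w=0,\ \int\rho w^2=1\Big\}.$$
This function is continuous for $t>0$, and minimizers are smooth.

Since $\Sigma$ is embedded, $\hat w_s$ can be approximated in $H^1$ by smooth functions with the same trace on $\Sigma$. As $t\to0$, the averaged measures converge weakly, and $\rho_t\to d\mathrm{vol}_\Sigma$ in $H^{-1}$. Thus (5.2) gives
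$$\limsup_{t\to0}\Phi(t)\le5\varepsilon.\tag{5.3}$$

A minimizer $w$ satisfies, for all $\varphi$,
$$\mathcal D_t(w,\varphi)+\frac\varepsilon\tau\int\nabla w\cdot\nabla\varphi+\varepsilon\tau\int\rho v\varphi=\Phi\int\rho w\varphi.\tag{5.4}$$
Put $G=\int(\Delta w)^2/\rho$, so that $G\ge E^2$. Taking $\varphi=-\Delta w/\rho$ gives
$$\tfrac12\mathsf R(w)+\varepsilon G/\tau+\varepsilon\tau=\Phi E .$$
Taking $\varphi=v$ gives $\varepsilon\tau F^2\le\Phi F$, because $2\mathcal D_t(w,v)=\mathsf R(v)\ge0$ and $F^2\le\int\rho v^2$.

Consequently, whenever $\Phi(t)\le6\varepsilon$,
$$\tau/6\le E\le6\tau,\qquad F\le6/\tau,\qquad G\le36\tau^2,\qquad\mathsf R(w)\le72\varepsilon\tau.\tag{5.5}$$

Apply Lemma 5.1(c), with $s=1/N$, to $w$ minus its spherical mean. For small $t$ this gives $1\le3\Theta E/\sqrt N$, so $\Theta\tau\ge\sqrt N/18$. Define $t_1$ by
$$\Theta\tau\sqrt{t_1}=\kappa:=\tfrac1{100}\sqrt{\varepsilon/n}<10^{-10}.$$
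Then $4Nt_1\le1$. If $t\le t_1$ and $\Phi(t)\le6\varepsilon$, then (5.1), (5.5) and Lemma 5.1(a) give
$$\|\Delta w\|_2^2\le\frac{36\,\varepsilon\tau}{nt}.\tag{5.6}$$

### Step 3. The bound $\Phi\le6\varepsilon$ persists until $t_1$

Use the minimizer $w$ at time $t$ as a competitor at nearby times, after subtracting its weighted mean. The subtraction has no first-order effect, since $\int\rho w=\int\rho v=0$. By the definition of the averaging,
$$\begin{aligned}\partial_t\mathcal D_t(w)&=2\sum_Z\mathcal D_t(Zw)+2\mathcal D_t(w,\Delta w),\\ \partial_t\int\rho w^2&=2\int\rho\big(|\nabla w|^2+w\Delta w\big),\\ \partial_tF&=2\int\rho\big(v\Delta w+2\nabla v\cdot\nabla w-\rho w^2\big).\end{aligned}$$
Use (5.4) with $\varphi=\Delta w$ and discard nonpositive terms. The upper right derivative of $\Phi$ then satisfies
$$\tfrac12D^+\Phi\le\sum_Z\mathcal D_t(Zw)+\frac\varepsilon\tau\|\Delta w\|_2^2+2\varepsilon\tau\int\rho\nabla v\cdot\nabla w .$$

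Splitting the Killing fields as in Lemma 5.1(a) gives
$$\sum_ZT(\nabla Zw,\nabla Zw)=\operatorname{tr}\big(T(D^2w)^2\big)+n\rho|\nabla w|^2-T(\nabla w,\nabla w).$$
By the second inequality in (5.1),
$$\tfrac12D^+\Phi\le\|\rho\|_\infty\Big(\mathsf R(w)+\frac{\varepsilon G}\tau+2\varepsilon\tau\sqrt{EF}\Big)+\frac n2\int\rho|\nabla w|^2 .$$

Apply Lemma 5.1(c) to each $Zw$, with $s=E/\|\Delta w\|_2^2\le1/N$, and sum. Since $\sum_Z\|\nabla Zw\|_2^2=\|\Delta w\|_2^2$, we get
$$\int\rho|\nabla w|^2\le3\Theta\sqrt E\,\|\Delta w\|_2 .$$
As long as $t\le t_1$ and $\Phi\le6\varepsilon$, the bounds (5.5), (5.6) and Lemma 5.1(b) now give
$$\tfrac12D^+\Phi\le\frac{\Theta\tau}{\sqrt t}\big(60\varepsilon+23\sqrt{n\varepsilon}\big)\le\frac{24\,\Theta\tau\sqrt{n\varepsilon}}{\sqrt t}.$$
The total increase up to $t_1$ is therefore at most $96\kappa\sqrt{n\varepsilon}=0.96\,\varepsilon$. By (5.3) and continuity, $\Phi(t_1)\le6\varepsilon$.

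### Step 4. A lower bound for $\|\Delta w\|_2$

Take $t=t_1$ and a minimizer $w$. Put
$$\bar w=P_tw,\qquad r=200\sqrt t,\qquad U=\{d_\Sigma\le r\}.$$
Then $\int_\Sigma\bar w^2\le\int\rho w^2=1$, and
$$\int_\Sigma\big(P_t(w^2)-\bar w^2\big)=2\int_0^t\!\!\int\rho_s|\nabla P_{t-s}w|^2\,ds\le2\Theta\sqrt t\,E\le12\kappa .$$
By (2.1), $P_t\mathbf 1_{U^c}\le2t/r^2$ on $\Sigma$. Therefore
$$\int_{U^c}\rho w^2=\int_\Sigma P_t(\mathbf 1_{U^c}w^2)\le\frac{4t}{r^2}+24\kappa<\frac1{72^2}.$$

Integration along normal geodesics, using the monotonicity of the Jacobian, gives
$$\|\bar w\|_{L^2(U)}\le\sqrt{2r}\,\|\bar w\|_{L^2(\Sigma)}+r\|\nabla\bar w\|_2 .$$
Also $\|w-\bar w\|_2^2\le tE$. Thus
$$\|w\|_{L^2(U)}\le t^{1/4}\big(20+201\sqrt{6\kappa}\big)\le21\,t^{1/4}.$$

Split $E=-\int w\Delta w$ into integrals over $U$ and $U^c$. By (5.5),
$$\frac\tau6\le E\le21\,t^{1/4}\|\Delta w\|_2+\frac{\sqrt G}{72}\le21\,t^{1/4}\|\Delta w\|_2+\frac\tau{12}.$$
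Hence $\|\Delta w\|_2^2\ge\tau^2/(252^2\sqrt t)$.

Comparison with (5.6) gives $\tau\sqrt{t_1}\le36\cdot252^2\,\varepsilon/n$. By the definition of $t_1$, this means
$$1\le3600\cdot252^2\,\Theta\sqrt{\varepsilon/n}=3600\cdot252^2\cdot\sqrt3\cdot10^{-9}<0.4 .$$
This contradiction proves Theorem B. ∎
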